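\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{theorem}

\def\Qp{\mathbb{Q}_p}
\def\Zp{\mathbb{Z}_p}
\def\ZZ{\mathbb{Z}}
\def\DD{\mathbb{D}}
\def\VV{\mathbb{V}}
\def\calA{\mathcal{A}}
\def\calE{\mathcal{E}}
\def\calF{\mathcal{F}}
\def\calO{\mathcal{O}}
\def\calQ{\mathcal{Q}}
\def\calV{\mathcal{V}}
\def\calW{\mathcal{W}}
\def\gothX{\mathfrak{X}}
\def\Kbar{\overline{K}}
\DeclareMathOperator{\FF}{FF}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Spa}{Spa}

\title{Admissible filtrations on $F$-isocrystals over projective varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

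\begin{document}

\begin{abstract}
We show that every convergent $F$-isocrystal on a smooth projective variety in characteristic $p$ arises, up to multiplicity and a finite extension of scalars, from an \'etale $\Qp$-local system on the analytic generic fibre of any projective lift. On a curve, multiplicity $2$ suffices and multiplicity $1$ does not.
\end{abstract}

\maketitle

\section*{Introduction}

A crystalline representation of the Galois group of a $p$-adic field is described by two pieces of linear algebra: an \emph{isocrystal}, which lives on the residue field, and a \emph{Hodge filtration}, which lives in characteristic $0$. Every isocrystal occurs. Indeed, Fontaine and Rapoport \cite{FR} showed that an isocrystal carries a weakly admissible filtration of any type allowed by Mazur's inequality, and Colmez and Fontaine \cite{CF} showed that such a filtration comes from a representation.

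This paper concerns the same existence question over a base. Let $\gothX$ be a smooth projective scheme over the ring of integers of a $p$-adic field $K$, with generic fibre $X$, and let $E$ be a convergent $F$-isocrystal on the special fibre. Then $E$ gives a vector bundle with connection on $X$, and one asks for a filtration on this bundle which comes from a $p$-adic \'etale local system. When $E$ is the cohomology of a smooth proper family which lifts to $\gothX$, the Hodge filtration will do. In general there is no such family, and two difficulties appear which are absent over a point. The filtration must satisfy Griffiths transversality, which is a differential equation. Moreover, weak admissibility at the rigid analytic points is not enough, as Hartl found \cite{Hartl}; one needs \emph{admissibility} at every point in the sense of Berkovich. For a constant isocrystal, the latter condition cuts out the period domains of Rapoport and Zink \cite{RZ}. Kedlaya \cite{Kedlaya} described it by slope theory, and closed by pointing to the interest of letting the isocrystal vary.

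Our main result is that the question has a positive answer, up to multiplicity, for every $E$ and every lift $\gothX$. \emph{For all large $m$, the $F$-isocrystal $E^{\oplus m}$ comes from a $\Qp$-local system on $X_{K'}$, for some finite extension $K'$ of $K$} (Corollary~\ref{C:multiple}). No multiplicity is needed if the rank of $E$ is large compared to $\dim X$ and the spread of the slopes (Theorem~\ref{T:main}). There is no restriction on $p$, on the ramification of $K$, or on the slopes. The proof also applies to varieties with bad reduction, and it characterizes, up to multiplicity, the connections which underlie de Rham local systems (Remark~\ref{R:RH}).

On a curve we obtain a close analogue of the Fontaine-Rapoport theorem. \emph{Every multiset of weights without gaps, whose polygon lies strictly below the generic Newton polygon of $E$ and has the same endpoints, belongs to an admissible filtration} (Theorem~\ref{T:curves}). Together with a theorem of Drinfeld and Kedlaya \cite{DK}, this shows that \emph{$E \oplus E$ always comes from a local system}. By Abe's theorem \cite{Abe}, one thereby attaches $p$-adic \'etale local systems in characteristic $0$ to $\ell$-adic sheaves on a projective curve over a finite field (Corollary~\ref{C:companion}).

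Our local systems are representations of de Jong's fundamental group \cite{deJong}. Like the Gross-Hopkins local system on the projective line \cite{GH}, they need not contain a global $\Zp$-lattice. This is essential: Example~\ref{E:elliptic} gives an $E$ on an elliptic curve which comes from no local system, and no multiple of which comes from a local system with a lattice.

Earlier constructions of crystalline local systems start from more data than an $F$-isocrystal. Faltings \cite{Faltings} starts from a strongly divisible filtered crystal with small weights, Lan, Sheng and Zuo \cite{LSZ} from a periodic Higgs bundle, and Guo and Reinecke \cite{GR} from a prismatic $F$-crystal. The recent monodromy theorems of Diao, Moon and Yao \cite{DMY} and of Du \cite{Du} go in the opposite direction, from local systems to isocrystals. The nearest complex analogue of our result is Simpson's theorem that a flat bundle on a projective curve has a transverse filtration whose graded Higgs bundle is semistable \cite{Simpson}.

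We obtain transversality by taking the filtration spanned by some global sections and their derivatives, as in the construction of opers from cyclic vectors (see \cite{Arinkin}). We then prove a Bertini theorem: a general such filtration is admissible everywhere. To give this meaning, we let the coefficients of the sections vary in $B_{\mathrm{dR}}^+$. For a generic choice, the lattice obtained at any point of $X$ falls short of being generic by at most $\dim X$ parameters, so what is needed is a lower bound for the codimension of the nonadmissible locus. Counting parameters in this way goes back to Colmez \cite{Colmez02}, and was applied to period domains in \cite{CFS, GL, Viehmann}; in particular, Gleason and Louren\c{c}o \cite{GL} proved that the admissible locus is dense. We require a bound which holds in any prescribed codimension, uniformly over all of the Newton polygons of $E$. We derive it from a quadratic inequality for modifications of vector bundles on the Fargues-Fontaine curve (Lemma~\ref{L:quadratic}).

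\section{Vector bundles on the Fargues-Fontaine curve}

Throughout, $K$ is a complete discretely valued field of characteristic $0$ with perfect residue field $k$ of characteristic $p$, and $C_0$ is the completion of an algebraic closure $\Kbar$. The letters $L$ and $C$, with or without decorations, denote complete algebraically closed extensions of $C_0$. We write $x_+ = \max\{x,0\}$.

\begin{defn}
Let $\FF_C$ be the Fargues-Fontaine curve of the tilt $C^\flat$. It has a point $\infty$ with completed local ring $B_C^+ = B_{\mathrm{dR}}^+(C)$, cut out by Fontaine's element $t \in H^0(\FF_{C_0}, \calO(1))$. We use the following facts from \cite{FF} or \cite[\S II.2]{FS}. Every vector bundle is a direct sum of the stable bundles $\calO(\lambda)$, $\lambda \in \mathbb{Q}$, and these are compatible with extension of $C$. Slopes add in tensor products. We have $H^0(\calO(\lambda)) = 0$ if and only if $\lambda < 0$, while $H^0(\calO) = \Qp$ and $H^1(\calO) = 0$.

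For a vector bundle $\calV$, write $\calV^\wedge$ for its completed stalk and $\calV_\infty$ for its fibre at $\infty$. A $B_C^+$-lattice $\Xi \subset \calV^\wedge[t^{-1}]$ determines a \emph{modification} $\calV_\Xi$, which agrees with $\calV$ away from $\infty$ and has completed stalk $\Xi$. For a subspace $A$ of $\calV_\infty$, let $\calV_A$ be the modification along
\[
\{y \in t^{-1}\calV^\wedge: (ty \bmod t) \in A\}.
\]
It has degree $\deg \calV + \dim A$, and for $A = \calV_\infty$ it is isomorphic to $\calV(1)$.
\end{defn}

\begin{defn}
If $\calV$ has rank $N$ and slopes $-s_1,\dots,-s_N$, define the convex nonincreasing function
\[
g_\calV(c) = \sum_{j=1}^N (s_j - c)_+ \qquad (c \in \mathbb{R}).
\]
Let $\calV^{\geq 0}$ be the largest subbundle with nonnegative slopes, and let $\calV^{<0}$ be the quotient. Put $\delta(\calV) = -\deg \calV^{<0}$, so that $g_\calV(c) = \delta(\calV(c))$ for $c \in \ZZ$. Note that $\delta(\calV) \geq -\deg \calV$, with equality if and only if $\calV$ has no positive slope. For a subspace $A$ of $\calV_\infty$, put
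\[
\rho(A) = \delta(\calV) - \delta(\calV_A), \qquad
\overline{A} = \ker\bigl(\calV_\infty \to ((\calV_A)^{<0})_\infty\bigr).
\]
\end{defn}

The slopes of $\calV_A$ depend on $A$ in a transcendental way, but $\rho$ is governed by linear conditions.

\begin{lemma} \label{L:matroid}
Let $A$ be a subspace of $\calV_\infty$.
\begin{enumerate}
\item[(a)]
For $v \in \calV_\infty$, $\rho(A + Cv)$ equals $\rho(A)$ if $v \in \overline{A}$, and $\rho(A)+1$ otherwise.
\item[(b)]
We have $\codim \overline{A} \geq \rho(\calV_\infty) - \rho(A)$.
\item[(c)]
If $\delta(\calV_A) > 0$ and $\codim \overline{A} \leq d$ for a positive integer $d$, then $\calV$ has a slope which is at most $-1/d$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $\calW = \calV_A$ and $\calQ = \calW^{<0}$. For $A' \supseteq A$, the bundle $\calV_{A'}$ is the modification of $\calW$ along the image of $A'$ in $\calW_\infty$. If $A' \subseteq \overline{A}$, then $\calV_{A'}$ is an extension of $\calQ$ by a bundle containing $\calW^{\geq 0}$ with finite colength. That bundle has nonnegative slopes, so $\rho(A') = \rho(A)$. If $v \notin \overline{A}$, then $\calV_{A+Cv}$ is an extension of $\calQ'$ by $\calW^{\geq 0}$, where $\calQ'$ is a bundle containing $\calQ$ with colength $1$. Nonzero subsheaves of $\calQ$ have degree at most $-1$, so $\calQ'$ has no positive slope. Hence $\delta(\calV_{A+Cv}) = -\deg \calQ' = \delta(\calW) - 1$. This proves (a). It also proves (b), since $\rho(\overline{A}) = \rho(A)$ and each further vector raises $\rho$ by at most $1$.

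In (c), the bundle $\calQ$ has rank $q \geq 1$ and degree at most $-1$. The image of $\calV$ in $\calQ$ has rank $q$ and colength at least $(q-d)_+$. So $\calV$ has a quotient of slope at most $-(1 + (q-d)_+)/q \leq -1/d$.
\end{proof}

\section{Fields of definition}

We count parameters using Abhyankar's invariant of an extension of valued fields.

\begin{defn}
For $L \subseteq L'$, let $\tau(L'/L)$ be the transcendence degree of the extension of residue fields, plus the rational rank of the quotient of the value groups. This is additive in towers and unchanged by tilting. If $L'$ is the completed algebraic closure of $L(y_1,\dots,y_n)$, then $\tau(L'/L)$ is at most the transcendence degree of $L(y_1,\dots,y_n)$ over $L$, by Abhyankar's inequality. For a Gauss norm in $n$ variables it equals $n$.

Let $\DD$ be the perfectoid open unit disc over $C_0$. It represents the functor of global sections of $\calO(1)$ on the relative Fargues-Fontaine curve \cite[Proposition~II.2.2]{FS}. In this way $\DD(C)$ is a $\Qp$-Banach space, which embeds continuously into $B_C^+$.
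\end{defn}

\begin{lemma} \label{L:disc}
For $h \geq 1$, there is a homomorphism $\DD^h \to B_{\mathrm{dR}}^+/t^h$ of sheaves on perfectoid spaces over $C_0$ such that for every $C$, the map $\DD(C)^h \to B_C^+/t^h$ is continuous and surjective, with kernel contained in $\DD(C_0)^h$.
\end{lemma}
\begin{proof}
Choose $t' \in \DD(C_0)$ not vanishing at $\infty$. Consider the surjection $\calO(1)^h \to \calO(h)/t^h\calO$ sending $(z_0,\dots,z_{h-1})$ to $\sum_i z_i t^i (t')^{h-1-i}$. Let $e_0,\dots,e_{h-1}$ be the standard basis, and put $e_h = 0$. The $h$ sections $t e_i - t' e_{i+1}$ lie in the kernel and have determinant $t^h$, so they identify the kernel with $\calO^h$. Now take global sections.
\end{proof}

\begin{defn}
Let $T$ be a $B_L^+$-module of finite length $\ell$, and let $y$ belong to $T_C = T \otimes_{B_L^+} B_C^+$. Write $T$ as a sum of cyclic modules. By Lemma~\ref{L:disc}, $y$ lifts to $\DD(C)^\ell$, and two lifts differ by an element of $\DD(C_0)^\ell$. So there is a smallest $L'$ between $L$ and $C$ with $y \in T_{L'}$: its tilt is the completed algebraic closure of the field generated over $L^\flat$ by the $\ell$ coordinates of a lift. Call this field $L(y)$, and define the \emph{defect} of $y$ by
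\[
\df(y/L) = \ell - \tau(L(y)/L) \geq 0.
\]
Using a Gauss point of $\DD^\ell$, we can always find an element of defect $0$ after enlarging $C$. For a pair of elements, we have $\df((y,z)/L) = \df(y/L) + \df(z/L(y))$. For $L \subseteq L' \subseteq C$, comparing the towers $L'(y)/L'/L$ and $L'(y)/L(y)/L$ gives
\begin{equation} \label{eq:base}
\df(y/L') \leq \df(y/L) + \tau(L'/L).
\end{equation}
\end{defn}

\begin{lemma} \label{L:defect}
Let $T$ and $y$ be as above.
\begin{enumerate}
\item[(a)]
If $f: T \to T'$ is a surjection of $B_L^+$-modules, then $\df(f(y)/L) \leq \df(y/L)$. In particular, if $f(y) = 0$, then $\df(y/L)$ is at least the length of $T'$.
\item[(b)]
If $tT = 0$ and $y$ lies on a closed $L$-subvariety of codimension $c$ in the vector space $T$, then $\df(y/L) \geq c$.
\item[(c)]
If $\calV$ is a vector bundle on $\FF_L$, then any section of $\calV$ over $\FF_C$ is defined over some $L'$ with $\tau(L'/L) \leq \deg \calV^{\geq 0}$.
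\end{enumerate}
\end{lemma}
\begin{proof}
For (a), put $L' = L(f(y))$ and lift $f(y)$ to $T_{L'}$. The lift differs from $y$ by an element of $(\ker f)_C$, so $\tau(L(y)/L')$ is at most the length of $\ker f$. Part (b) is Abhyankar's inequality.

For (c), we may assume that $\calV = \calV^{\geq 0}$. By Lemma~\ref{L:matroid}(a), a bundle of negative degree with no positive slope lies with colength $1$ in another bundle with no positive slope. Applying this repeatedly to $\calV^\vee$ and dualizing, we find an exact sequence $0 \to \calO^N \to \calV \to T \to 0$, in which $T$ is supported at $\infty$ and has length $\deg \calV$. Since $H^0(\calO) = \Qp$ and $H^1(\calO) = 0$ over every field, a section of $\calV$ is defined over the field of definition of its image in $T_C$.
\end{proof}

\begin{defn} \label{D:type}
A \emph{type} is a sequence of integers $a = (a_1 \geq \cdots \geq a_N \geq 0)$. We always write
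\[
h = a_1, \qquad r_i = \#\{j: a_j \geq i\} \quad (1 \leq i \leq h),
\]
and we put
\[
\langle a \rangle = \sum_{i=1}^h r_i(N - r_i) = \sum_{j,l} (a_j - a_l)_+.
\]
Let $M$ be a free $B_L^+$-module of rank $N$. A lattice $\Xi \supseteq M_C$ has \emph{type $a$} if it is spanned by the $t^{-a_j}v_j$ for some basis $v_1,\dots,v_N$ of $M_C$. Put $\Xi_i = \Xi \cap t^{-i}M_C$. Then $\Xi_i$ is obtained from $\Xi_{i-1}$ by means of a subspace $A_i \subseteq \Xi_{i-1}/t\Xi_{i-1}$ of dimension $r_i$. Put $L_0 = L$, and let $L_i$ be the smallest extension of $L_{i-1}$ over which $A_i$ is defined. Thus $L_h$ is the smallest field of definition of $\Xi$. The numbers
\[
\epsilon_i = r_i(N - r_i) - \tau(L_i/L_{i-1})
\]
are nonnegative, because $A_i$ is a point of a Grassmannian over $L_{i-1}$. We call $\epsilon_i$ the \emph{defect} of the subspace $A_i$ over $L_{i-1}$, and we put
\[
\df(\Xi/L) = \epsilon_1 + \cdots + \epsilon_h = \langle a \rangle - \tau(L_h/L).
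\]
A \emph{frame} of $\Xi$ is a tuple $v \in (M_C/t^h)^{r_1}$ such that $\Xi = M_C + \sum_j B_C^+ t^{-a_j} v_j$. For $h=1$, this is just a basis of $A_1$.
\end{defn}

\begin{lemma} \label{L:frame}
Every frame $v$ of $\Xi$ satisfies $\df(v/L) \geq \df(\Xi/L)$. After enlarging $C$, there is a frame for which equality holds.
\end{lemma}
\begin{proof}
Every frame lies in $\bigoplus_{j \leq r_1} (M_C \cap t^{a_j}\Xi)/t^h M_C$. This module has the form $T_C$ for a module $T$ over $B_{L_h}^+$, and it has colength $\sum_{j,l}(a_j - a_l)_+ = \langle a \rangle$ in $(M_C/t^h)^{r_1}$. Since a frame determines $\Xi$, we have $L(v) \supseteq L_h$. By the additivity of $\tau$, the difference $\df(v/L) - \df(\Xi/L)$ is the defect over $L_h$ of $v$ as an element of $T_C$.

It remains to see that an element $v$ of $T_C$ of defect $0$ is a frame. By Nakayama's lemma, $v$ is a frame when the $t^{-a_j}v_j$ span the vector space $\Xi/(M_C + t\Xi)$. This is a nonempty Zariski open condition on the image of $v$ in $T_C/tT_C$, and it is defined over $L_h$. So it holds by Lemma~\ref{L:defect}(a,b).
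\end{proof}

\section{Filtered $F$-isocrystals and admissibility}

For the rest of the paper, $X$ is a smooth, projective, geometrically connected variety over $K$ of dimension $d \geq 1$, which we also view as an adic space. We let $(E, \nabla)$ be a vector bundle of rank $N$ on $X$ with an integrable connection. By a \emph{geometric point} we mean a point with values in some $C$.

\begin{defn}
Let $S = \Spa(R,R^+)$ be an affinoid perfectoid space with a map $x: S \to X$. Since $X$ is smooth, $x$ lifts to a $K$-morphism $\tilde{x}$ from the formal spectrum of $B_{\mathrm{dR}}^+(R)$ to $X$. The Taylor series of $\nabla$ identifies the modules $\tilde{x}^* E$ for different lifts; call the resulting module $M_x$.

A \emph{Frobenius structure} on $E$ consists of vector bundles $\calE_x$ on the relative curves $\FF_S$, together with isomorphisms $\calE_x^\wedge \cong M_x$, all compatible with pullback in $S$. The \emph{slopes of $E$} at a geometric point $x$ are the negatives of the slopes of $\calE_x$. Their sum is independent of $x$. They are bounded on $X$, because the slope polygon is semicontinuous and $X$ is quasicompact; see \cite[Theorem~7.4.5]{KL} or \cite[Theorem~II.2.19]{FS}.
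\end{defn}

\begin{example} \label{E:isocrystal}
Suppose that $X$ is the generic fibre of a smooth projective $\calO_K$-scheme $\gothX$. A convergent $F$-isocrystal on $\gothX_k$ gives a bundle with connection $E$ on $X$. Its value on $B_{\mathrm{crys}}^+(R^+)$ is a $\phi$-module, and so defines a vector bundle $\calE_x$ on $\FF_S$. The comparison of crystalline and de Rham realizations identifies $\calE_x^\wedge$ with $M_x$ (see \cite[\S 2]{GR}). We denote both the $F$-isocrystal and this connection with Frobenius structure by $E$.

The slopes of $E$ at $x$ are the Newton slopes of the $F$-isocrystal at the specialization of $x$ \cite[\S 11.1]{FF}. Their polygon lies on or above the generic Newton polygon, with the same endpoints \cite[Theorem~2.3.1]{Katz}.
\end{example}

\begin{defn}
Fix a Frobenius structure on $E$. Let $\Fil^\bullet$ be a finite decreasing filtration of $E$ by subbundles which is \emph{transverse}, meaning that $\nabla(\Fil^i) \subseteq \Fil^{i-1} \otimes \Omega^1_X$. Its \emph{weights} form the multiset containing $i$ as often as the rank of $\Fil^i/\Fil^{i+1}$. Let $\xi$ generate the kernel of $B_{\mathrm{dR}}^+(R) \to R$. By transversality, the lattice
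\[
\Xi_x = \sum_i \xi^{-i}\, \tilde{x}^* \Fil^i \subset M_x[\xi^{-1}]
\]
does not depend on $\tilde{x}$. Let $\calV_x$ be the modification of $\calE_x$ along $\Xi_x$. We say that $\Fil^\bullet$ is \emph{admissible} if $\calV_x$ is a trivial bundle for every geometric point $x$.

Tensoring the Frobenius structure with $\calO(w)$ lowers the slopes of $E$ by $w$. If we also lower the weights by $w$, then admissibility is unaffected. We call this operation \emph{twisting}.
\end{defn}

\begin{theorem}[Kedlaya-Liu] \label{T:KL}
Let $\calV$ be a vector bundle on $\FF_S$. The points of $S$ at which $\calV$ is geometrically trivial form an open set. Over this set, $\calV = \VV \otimes_{\Qp} \calO$ for a pro-\'etale $\Qp$-local system $\VV$, which depends functorially on $\calV$.
\end{theorem}
\begin{proof}
See \cite[Theorems~7.4.5 and~8.5.12]{KL}, or \cite[Theorem~II.2.19 and Corollary~II.2.20]{FS}.
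\end{proof}

An admissible filtration thus yields a $\Qp$-local system $\VV$ on $X$, and we say that $E$ \emph{comes from} $\VV$. Since $\VV \otimes B_{\mathrm{dR}}^+ = \Xi$, the local system is de Rham in the sense of \cite{Scholze}, with associated filtered connection $(E, \nabla, \Fil^\bullet)$. In the setting of Example~\ref{E:isocrystal}, the stalk of $\VV$ at a rigid analytic point is the crystalline representation attached by Fontaine to the fibre of $(E, \Fil^\bullet)$; see \cite[Chapter~10]{FF}.

\section{Admissibility at lattices of small defect}

In this section we work over a single field $L$, and $d$ may be any positive integer. We show that the nonadmissible lattices have codimension greater than $d$, provided that there is enough room between the Newton and Hodge polygons.

\begin{defn} \label{D:margin}
Let $a$ be a type with $h \geq 1$. For integers $c \geq 0$, put
\[
G(c) = \sum_j (a_j - c)_+ = \sum_{i > c} r_i.
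\]
Let $s_1,\dots,s_N$ be real numbers, and put $g(c) = \sum_j (s_j - c)_+$. We say that the $s_j$ have \emph{margin $d$} with respect to $a$ if the following conditions hold.
\begin{enumerate}
\item[(a)]
We have $\sum_j s_j = \sum_j a_j$, and $0 \leq s_j < h - 1 + 1/d$ for all $j$.
\item[(b)]
For $c = 1,\dots,h-1$, we have $g(c) \leq G(c) - d$.
\item[(c)]
For $c = 0,\dots,h-2$, we have $g(c + 1/d) \leq G(c) - r_h - d - d(d-1)h$.
\end{enumerate}
\end{defn}

\begin{lemma} \label{L:quadratic}
Let $\calV$ be a vector bundle on $\FF_L$. Let $A \subseteq \calV_\infty \otimes_L C$ be a subspace of dimension $r$ and defect $\epsilon$ over $L$. For $c \in \ZZ$, put
\[
x = g_\calV(c) - r, \qquad y = g_\calV(c+1), \qquad z = g_{\calV_A}(c).
\]
Then $z \geq \max\{x,y\}$ and $(z-x)(z-y) \leq \epsilon$. In particular,
\[
z \leq \max\{x,\ y,\ \min\{x,y\} + \epsilon\}.
\]
\end{lemma}
\begin{proof}
Replacing $\calV$ by $\calV(c)$, we may take $c = 0$. Then $z - x = r - \rho(A)$ and $z - y = \rho(\calV_\infty) - \rho(A)$, and both are nonnegative by Lemma~\ref{L:matroid}(a).

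By Lemma~\ref{L:frame}, we may choose a basis $v_1,\dots,v_r$ of $A$ of defect $\epsilon$. Let $A^{(j)}$ be the span of $v_1,\dots,v_j$. By Lemma~\ref{L:matroid}(a), there are exactly $z - x$ indices $j$ with $v_j \in \overline{A^{(j-1)}}$. This subspace is defined over $L(v_1,\dots,v_{j-1})$, and has codimension at least $z - y$ by Lemma~\ref{L:matroid}(b). So for each such index, $v_j$ has defect at least $z-y$ over $L(v_1,\dots,v_{j-1})$. Adding these defects gives $(z-x)(z-y) \leq \epsilon$. The last assertion follows because $x,y,z$ are integers.
\end{proof}

Lemma~\ref{L:quadratic} only sees integer twists. We need one estimate involving fractional slopes.

\begin{lemma} \label{L:fractional}
Let $\calE$ be a vector bundle on $\FF_L$ with slopes $-s_1,\dots,-s_N$, where the $s_j$ have margin $d$ with respect to $a$. Put $a'_j = \min\{a_j, h-1\}$. If $\Xi'$ is a lattice of type $a'$ with $\df(\Xi'/L) < d$, then every slope of $\calE_{\Xi'}$ is greater than $-1/d$.
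\end{lemma}
\begin{proof}
For $h=1$ this is part of Definition~\ref{D:margin}(a), so let $h \geq 2$. Suppose that the conclusion fails. Then $\calE_{\Xi'}$ has a nonzero map to $\calO(-1/d)$. Taking a stable summand of the image, we get a surjection $\calE_{\Xi'} \to \calQ = \calO(\lambda)$, where $\lambda \leq -1/d$ and $\calQ$ has rank $q \leq d$. Let $\psi$ be its restriction to $\calE$, and let $\calQ'$ be the image of $\psi$. Then $\calQ/\calQ' \cong \bigoplus_{l=1}^q B_C^+/t^{b_l}$ for some integers $0 \leq b_1 \leq \cdots \leq b_q$. As a quotient of $\calE$, the bundle $\calQ'$ has slope greater than $-(h-1+1/d)$. Therefore
\begin{equation} \label{eq:bsum}
b_1 + \cdots + b_q < q(h-1), \qquad \text{and so } b_1 \leq h-2.
\end{equation}

We first bound the number of parameters in $\psi$. Applying Definition~\ref{D:type} to the dual of $\calQ'$, we see that $\calQ'$ is defined over some $L'$ with
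\[
\tau(L'/L) \leq (q-1)(b_1 + \cdots + b_q) \leq d(d-1)h.
\]
Let $\lambda_1 \geq \cdots \geq \lambda_q$ be the slopes of $\calQ'$. A subbundle of $\calQ'$ of rank $n$ has colength at least $b_1 + \cdots + b_n$ in its saturation in $\calQ$, as one sees by taking $n$-th exterior powers. Since $\calQ$ is stable, it follows that $\sum_{l \leq n} \lambda_l \leq \sum_{l \leq n} (\lambda - b_l)$, with equality for $n = q$. Since $g$ is convex and nonincreasing, this majorization gives
\[
\deg (\calE^\vee \otimes \calQ')^{\geq 0} = \sum_l g(-\lambda_l) \leq \sum_l g(b_l - \lambda) \leq \sum_l g(b_l + 1/d).
\]
By Lemma~\ref{L:defect}(c), $\psi$ is defined over some $L''$ with
\[
\tau(L''/L) \leq d(d-1)h + \sum_l g(b_l + 1/d).
\]

We next count the conditions which $\psi$ imposes on $\Xi'$. By Lemma~\ref{L:frame}, choose a frame $v$ with $\df(v/L) = \df(\Xi'/L)$. Since $\psi$ extends to $\calE_{\Xi'}$, the tuple $v$ lies in the kernel of the map
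\[
(\calE^\wedge/t^{h-1})^{r_1} \to \bigoplus_{j \leq r_1} \calQ^\wedge/t^{a'_j}
\]
induced by $\psi$. This map is defined over $L''$, and its image has length $\sum_{j,l} (a'_j - b_l)_+$. By Lemma~\ref{L:defect}(a) and \eqref{eq:base},
\[
\df(\Xi'/L) \geq \sum_{l=1}^q \Bigl( \sum_j (a'_j - b_l)_+ - g(b_l + 1/d) \Bigr) - d(d-1)h.
\]
If $b_l \geq h-1$, the $l$-th term vanishes. If $b_l \leq h-2$, it equals $G(b_l) - r_h - g(b_l + 1/d)$, which is at least $d + d(d-1)h$. The second case occurs by \eqref{eq:bsum}. So $\df(\Xi'/L) \geq d$, a contradiction.
\end{proof}

\begin{theorem} \label{T:codim}
Let $\calE$ be a vector bundle on $\FF_L$ with slopes $-s_1,\dots,-s_N$, where the $s_j$ have margin $d$ with respect to $a$. If $\Xi$ is a lattice of type $a$ with $\df(\Xi/L) \leq d$, then $\calE_\Xi$ is trivial.
\end{theorem}
\begin{proof}
Use the notation of Definition~\ref{D:type}, and put $\calV_i = \calE_{\Xi_i}$. Then $\calV_{i-1}$ is defined over $L_{i-1}$, and $\calV_i$ is its modification along $A_i$. For $0 \leq c \leq h-i$, put $\Delta_i(c) = g_{\calV_i}(c) - G(i+c)$. We claim that for $i = 0,\dots,h-1$,
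\begin{equation} \label{eq:induction}
\begin{aligned}
\Delta_i(c) &\leq 0 && (0 \leq c \leq h-i), \\
\Delta_i(c) &\leq \epsilon_1 + \cdots + \epsilon_i - d && (0 < c < h-i).
\end{aligned}
\end{equation}
For $i=0$, this follows from Definition~\ref{D:margin}(a,b). For $i \geq 1$, apply Lemma~\ref{L:quadratic} to $\calV_{i-1}$ and $A_i$. In the notation of that lemma,
\[
x - G(i+c) = \Delta_{i-1}(c) + r_{i+c} - r_i \leq \Delta_{i-1}(c), \qquad y - G(i+c) = \Delta_{i-1}(c+1).
\]
Hence
\[
\Delta_i(c) \leq \max\bigl\{\Delta_{i-1}(c),\ \Delta_{i-1}(c+1),\ \min\{\Delta_{i-1}(c), \Delta_{i-1}(c+1)\} + \epsilon_i\bigr\}.
\]
Since $i \leq h-1$, at least one of $c$ and $c+1$ lies strictly between $0$ and $h-i+1$. Both do so if $0 < c < h-i$. As $\epsilon_1 + \cdots + \epsilon_i \leq d$, this proves \eqref{eq:induction} by induction.

Put $\calW = \calV_{h-1}$, which has degree $-r_h$. By \eqref{eq:induction}, we have $\delta(\calW) = r_h$ and $g_\calW(1) = 0$. Since $\calV_h$ has degree $0$, it suffices to show that $\delta(\calV_h) = 0$. If $\epsilon_h = 0$, this follows from Lemma~\ref{L:quadratic} with $c=0$.

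If $\epsilon_h > 0$, then $\df(\Xi_{h-1}/L) < d$, so all slopes of $\calW$ are greater than $-1/d$ by Lemma~\ref{L:fractional}. Choose a basis $v_1,\dots,v_{r_h}$ of $A_h$ of defect $\epsilon_h$ over $L_{h-1}$, and let $A^{(j)}$ be the span of $v_1,\dots,v_j$. Suppose that $\delta(\calV_h) > 0$. By Lemma~\ref{L:matroid}(a), there is an index $j$ with $v_j \in \overline{A^{(j-1)}}$, and we have $\delta(\calW_{A^{(j-1)}}) > 0$. By Lemma~\ref{L:defect}(b), $\overline{A^{(j-1)}}$ has codimension at most $\epsilon_h \leq d$. Lemma~\ref{L:matroid}(c) then gives a slope of $\calW$ which is at most $-1/d$, a contradiction.
\end{proof}

\section{Osculating filtrations}

We now return to $X$, and produce enough transverse filtrations for Theorem~\ref{T:codim} to apply at all points at once.

\begin{defn}
A \emph{weight function} is a map $w: \ZZ_{\geq 0} \to \ZZ_{\geq 0}$ which is eventually zero and satisfies $w(e) - 1 \leq w(e+1) \leq w(e)$. Given weight functions $w_1,\dots,w_n$, let $I$ be the set of pairs $(\sigma, \alpha) \in \{1,\dots,n\} \times \ZZ_{\geq 0}^d$ with $w_\sigma(|\alpha|) > 0$. Assume that
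\[
1 \leq \#I \leq N-d.
\]
List the numbers $w_\sigma(|\alpha|)$ for $(\sigma,\alpha) \in I$ in decreasing order, and append zeroes to obtain a type $a$ of length $N$. We call such a type \emph{osculating}.

Choose a line bundle $\calA$ on $X$ so ample that $W = H^0(X, E \otimes \calA)$ generates the jets of $E \otimes \calA$ of order $|\alpha|$ at every point, for all $(\sigma,\alpha) \in I$. Let $K'$ be a finite extension of $K$, and let $u = (u_1,\dots,u_n)$ belong to $W^n \otimes_K K'$. Locally on $X$, choose \'etale coordinates and a trivialization of $\calA$, and form the iterated derivatives $\nabla^\alpha u_\sigma$. We say that $u$ is \emph{nondegenerate} if those indexed by $I$ are linearly independent at every point. In this case, define the \emph{osculating filtration} of $E_{K'}$ by
\[
\Fil^i = E_{K'} \quad (i \leq 0), \qquad
\Fil^i = \operatorname{span}\{\nabla^\alpha u_\sigma: w_\sigma(|\alpha|) \geq i\} \quad (i \geq 1).
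\]
A change of the local choices replaces $\nabla^\alpha u_\sigma$ by a combination of derivatives of $u_\sigma$ of order at most $|\alpha|$. Since $w_\sigma$ is nonincreasing, the filtration is well defined. It is transverse since $w_\sigma(e+1) \geq w_\sigma(e)-1$, and its weights are $a_1,\dots,a_N$.
\end{defn}

\begin{theorem} \label{T:Bertini}
Let $a$ be an osculating type. Suppose that $E$ has a Frobenius structure whose slopes at every geometric point have margin $d$ with respect to $a$. Then there is a $p$-adically dense set of $u \in W^n \otimes_K \Kbar$ which are nondegenerate and have admissible osculating filtration.
\end{theorem}
\begin{proof}
We begin by enlarging the parameter space. Put $T = W^n \otimes_K B_{C_0}^+/t^h$, let $\ell$ be its length, and put $P = \DD^\ell$. By Lemma~\ref{L:disc}, a map from an affinoid perfectoid $S = \Spa(R,R^+)$ to $P$ gives an element $u$ of $W^n \otimes_K B_{\mathrm{dR}}^+(R)/t^h$. Suppose that $S$ also has a map $x$ to $X$. Working locally on $S$, choose coordinates, a trivialization of $\calA$ and a lift $\tilde{x}$. Extending $\tilde{x}^* \circ \nabla^\alpha$ linearly from $W$, we get elements $v_{\sigma,\alpha} = \tilde{x}^* \nabla^\alpha u_\sigma$ of $M_x/t^h$. Put
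\[
\Xi_{u,x} = M_x + \sum_{\sigma,\alpha} B_{\mathrm{dR}}^+(R)\, t^{-w_\sigma(|\alpha|)} v_{\sigma,\alpha}.
\]
As before, this is independent of the coordinates and the trivialization. By Taylor's formula, changing $\tilde{x}$ adds to $v_{\sigma,\alpha}$ a combination of the elements $t^{|\beta|} v_{\sigma,\alpha+\beta}$ with $\beta \neq 0$. Since $w_\sigma(|\alpha|) - |\beta| \leq w_\sigma(|\alpha+\beta|)$, the module $\Xi_{u,x}$ is also independent of $\tilde{x}$.

Consider the product $P \times_{C_0} X_{C_0}$ as a diamond. The locus where the $v_{\sigma,\alpha}$ indexed by $I$ are linearly independent modulo $t$ is open. Over it, $\Xi_{u,x}$ is a lattice of type $a$, and defines a modification of $\calE_x$. Call a point \emph{good} if it lies in this locus and the modification is geometrically trivial there. This depends only on the rank $1$ generization of the point, and the good points form an open set by Theorem~\ref{T:KL}. Since $X$ is proper, the set $U$ of points of $P$ whose entire fibre is good is open.

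We claim that $U$ contains the Gauss point of every closed polydisc in $P$. Let $(u,x)$ be a $C$-valued point of the fibre over such a Gauss point, so that $\df(u/C_0) = 0$. Let $L$ be the completed algebraic closure of the field generated over $C_0$ by the coordinates of $x$. Then $\tau(L/C_0) \leq d$, so $\df(u/L) \leq d$ by \eqref{eq:base}. The bundle $\calE_x$ is defined over $L$, and we may take $\tilde{x}$ to be defined over $B_L^+$. The map
\[
T_L \to (M_x/t^h)^I, \qquad u \mapsto v = (v_{\sigma,\alpha})_{(\sigma,\alpha) \in I},
\]
is surjective, by the choice of $\calA$ and Nakayama's lemma. By Lemma~\ref{L:defect}(a), both $v$ and its reduction modulo $t$ have defect at most $d$ over $L$. The linearly dependent tuples form a subvariety of codimension $N - \#I + 1 > d$, so $v$ is linearly independent modulo $t$ by Lemma~\ref{L:defect}(b). Thus $v$ is a frame of $\Xi_{u,x}$, and $\df(\Xi_{u,x}/L) \leq d$ by Lemma~\ref{L:frame}. By Theorem~\ref{T:codim}, the point $(u,x)$ is good. This proves the claim.

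The underlying space of $P$ is that of an ordinary open polydisc over $C_0^\flat$, so each of its nonempty open subsets contains a $C_0$-point. Applying the claim to small polydiscs, we find that $U(C_0)$ is open and dense in the Banach space $P(C_0)$. By the open mapping theorem, its image in $T$ is open and dense. By a theorem of Colmez \cite{Colmez12}, $\Kbar$ is dense in $B_{C_0}^+/t^h$. So the elements of $W^n \otimes_K \Kbar$ lying in the image of $U(C_0)$ are dense in $T$, and hence in $T/tT = W^n \otimes_K C_0$.

Let $u$ be such an element, defined over a finite extension $K'$ of $K$. Then $u$ is nondegenerate, and $\Xi_{u,x}$ is the lattice $\Xi_x$ attached to its osculating filtration. Since every point of $X_{K'}$ lifts to $X_{C_0}$, this filtration is admissible.
\end{proof}

\section{Existence of local systems}

It remains to find osculating types with the required margin.

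\begin{theorem} \label{T:main}
For all integers $d \geq 1$ and $\beta \geq 0$, there are integers $h$ and $N_0$ with the following property. Let $X$ have dimension $d$, and let $E$ have rank $N \geq N_0$. Suppose that $E$ has a Frobenius structure whose slopes at all points lie in one interval of length $\beta$. Then for some finite extension $K'$ of $K$, $E_{K'}$ has an admissible filtration whose weights span an interval of length $h$. In particular, $E_{K'}$ comes from a $\Qp$-local system on $X_{K'}$.
\end{theorem}
\begin{proof}
After twisting, we may assume that all slopes lie in $[1,b]$, where $b = \beta+2$. Let $s \in [N, bN]$ be their sum, which is an integer. Choose $h \geq b+1$ so large that
\[
\frac{b(b+1)(d+1)}{d+h} \leq \frac{1}{4d}.
\]
Put $D = \binom{d+h}{d+1} = \sum_{i=1}^h \binom{d+h-i}{d}$, and write $s = n_1 D + n_2$ with $0 \leq n_2 < D$. Take $n_1$ copies of the weight function $e \mapsto (h-e)_+$ and $n_2$ copies of $e \mapsto (1-e)_+$. Then
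\[
r_1 = n_1 \binom{d+h-1}{d} + n_2 \leq \frac{d+1}{d+h}\, s + D, \qquad
r_i = n_1 \binom{d+h-i}{d} \quad (2 \leq i \leq h),
\]
and $r_1 + \cdots + r_h = s$. If $N_0$ is large enough in terms of $d$ and $\beta$, then we have $r_1 \leq N-d$ and
\[
(b+1) r_1 \leq \frac{N}{2d}, \qquad \min\Bigl\{ n_1, \frac{N}{2d} \Bigr\} \geq d + d(d-1)h.
\]
In particular, we have an osculating type.

We check Definition~\ref{D:margin} at an arbitrary point. Condition (a) holds because $b \leq h-1$. For the others, note that $g(c) = s - cN$ for $0 \leq c \leq 1$, that $g(c) = 0$ for $c \geq b$, and that $G(c) \geq s - cr_1$. Hence
\[
G(c) - g(c) \geq
\begin{cases}
N - br_1 \geq N/2 & (1 \leq c < b), \\
r_h \geq n_1 & (b \leq c \leq h-1),
\end{cases}
\]
and
\[
G(c) - r_h - g(c+1/d) \geq
\begin{cases}
N/d - (b+1)r_1 \geq N/(2d) & (0 \leq c < b), \\
r_{h-1} \geq n_1 & (b \leq c \leq h-2).
\end{cases}
\]
These give (b) and (c), so Theorem~\ref{T:Bertini} applies.
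\end{proof}

\begin{cor} \label{C:multiple}
Let $E$ be any connection with Frobenius structure on $X$; for instance, a convergent $F$-isocrystal on the special fibre of a smooth projective model. For every sufficiently large $m$, there is a finite extension $K'$ of $K$ such that $E^{\oplus m}$ comes from a $\Qp$-local system on $X_{K'}$.
\end{cor}
\begin{proof}
The slopes of $E^{\oplus m}$ lie in a bounded interval which does not depend on $m$.
\end{proof}

For the rest of this section, let $X$ be the generic fibre of a smooth projective curve $\gothX$ over $\calO_K$. A multiset of integers has \emph{no gaps} if its underlying set consists of consecutive integers. Newton and Hodge polygons are taken to be convex and to start at the origin.

\begin{theorem} \label{T:curves}
Let $E$ be a convergent $F$-isocrystal of rank $N \geq 2$ on the curve $\gothX_k$. Let $H$ be a multiset of $N$ integers with no gaps. Suppose that the polygon of $H$ has the same endpoints as the generic Newton polygon of $E$, and lies strictly below it elsewhere. Then over some finite extension of $K$, $E$ has an admissible filtration with weights $H$.
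\end{theorem}
\begin{proof}
After twisting, we may write $H$ as a type $a$ with $a_N = 0$. The hypothesis forces $h \geq 1$. Put $w(e) = a_{e+1}$ for $e < N$, and $w(e) = 0$ otherwise. This is a weight function because $H$ has no gaps, and it exhibits $a$ as an osculating type for $d=1$.

At any point, the polygon of the slopes $s_j$ lies strictly above that of $H$ away from the endpoints, by Example~\ref{E:isocrystal}. So $0 < s_j < h$, which gives Definition~\ref{D:margin}(a). Let $c$ be an integer with $0 < c < h$, and let $r$ be the number of slopes greater than $c$. Then $g(c)$ is the sum of the $r$ largest slopes, minus $rc$. If $0 < r < N$, this is less than $a_1 + \cdots + a_r - rc \leq G(c)$. It is also less than $G(c)$ if $r = 0$ or $r = N$, because $a_1 > c > a_N$. Since $g(c)$ is an integer, condition (b) follows. Finally, for $0 \leq c \leq h-2$,
\[
g(c+1) \leq G(c+1) - 1 = G(c) - r_{c+1} - 1 \leq G(c) - r_h - 1,
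\]
which is condition (c). Now apply Theorem~\ref{T:Bertini}.
\end{proof}

\begin{cor} \label{C:double}
Let $E$ be a convergent $F$-isocrystal on the curve $\gothX_k$. For every $m \geq 2$, there is a finite extension $K'$ of $K$ such that $E^{\oplus m}$ comes from a $\Qp$-local system on $X_{K'}$.
\end{cor}
\begin{proof}
We may assume that $E$ is indecomposable. By \cite[Theorem~1.1.5]{DK}, consecutive generic slopes of $E$ then differ by at most $1$. Replace each block of equal generic slopes $s$ by integers from $\{\lfloor s \rfloor, \lceil s \rceil\}$, keeping the number of terms and their sum. The resulting multiset $H_0$ has no gaps, and its polygon lies on or below the generic Newton polygon.

If all elements of $H_0$ equal one integer $w$, then all slopes of $E$ at all points equal $w$, and the filtration with the single weight $w$ is admissible. Otherwise, take $m$ copies of $H_0$, lower one smallest element by $1$, and raise one largest element by $1$. This lowers the polygon strictly between its endpoints. It creates no gap, because $m \geq 2$. So Theorem~\ref{T:curves} applies to $E^{\oplus m}$.
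\end{proof}

\begin{cor} \label{C:companion}
Suppose that $k$ is finite. Fix a prime $\ell \neq p$ and an isomorphism $\overline{\mathbb{Q}}_\ell \cong \overline{\mathbb{Q}}_p$. Let $\calF$ be an irreducible lisse $\overline{\mathbb{Q}}_\ell$-sheaf on the curve $\gothX_k$ with determinant of finite order. Then there are finite extensions $K'/K$ and $\Lambda/\Qp$, and a de Rham $\Qp$-local system $\VV$ on $X_{K'}$, with the following property. For each rigid analytic point $x$, the representation $\VV_x$ is crystalline. If $x$ reduces to $\bar{x} \in \gothX(\mathbb{F}_{p^f})$, where $\mathbb{F}_{p^f}$ is the residue field of $K'(x)$, then
\[
\det(1 - Z\phi^f \mid D_{\mathrm{crys}}(\VV_x)) = \operatorname{Norm}_{\Lambda/\Qp} \det(1 - Z\operatorname{Frob}_{\bar{x}} \mid \calF)^2.
\]
\end{cor}
\begin{proof}
By Abe \cite{Abe}, there is a convergent $F$-isocrystal on $\gothX_k$, with coefficients in some $\Lambda$, which has the same Frobenius polynomials as $\calF$. Forget the action of $\Lambda$, and apply Corollary~\ref{C:double} with $m=2$.
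\end{proof}

\section{Further remarks}

\begin{example} \label{E:elliptic}
We show that one can neither drop the multiplicity nor ask for a lattice. Let $k$ be algebraically closed. Let $\gothX$ be an elliptic curve with ordinary reduction, whose Serre-Tate parameter is not a root of unity. Over any finite extension $K'$, the only line in $H^1(X_{\Kbar}, \Qp)$ stable under the Galois group is the one corresponding to the slope $0$ part of crystalline cohomology. Let $\eta$ be a nonzero crystalline class with $\phi(\eta) = p\eta$. It follows that $\eta \notin \Fil^1 H^1_{\mathrm{dR}}(X)$. The class $\eta$ defines an extension of $F$-isocrystals
\[
0 \to E_0 \to E \to E_1 \to 0,
\]
where $E_i$ is constant of rank $1$ and slope $i$. This extension does not split as a sequence of vector bundles on $X$.

An admissible filtration on $E_{K'}$ would have weights $i$ and $1-i$ for some $i \leq 0$. By weak admissibility, the line $\Fil^1$ would differ from $E_0$ at every closed point, and so would split the sequence. Hence $E$ comes from no local system.

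Now suppose that $E^{\oplus m}_{K'}$ comes from a local system $\VV$ with a $\Zp$-lattice. The comparison theorem \cite[Theorem~8.4]{Scholze} applies to $\VV$, and also to its subquotients, which are de Rham \cite[Theorem~3.9]{LZ}. So $V_0 = H^0(X_{\Kbar}, \VV)$ has dimension $m$ and corresponds to $E_0^{\oplus m}$, while $V_1 = \VV/V_0$ is geometrically constant. The connecting homomorphism gives a Galois-equivariant map $V_1 \otimes V_0^\vee \to H^1(X_{\Kbar}, \Qp)$. By comparison, its image is a line whose de Rham realization is spanned by $\eta$. This is a contradiction.
\end{example}

\begin{remark}
The hypotheses of Theorem~\ref{T:curves} are close to being necessary. By weak admissibility at a point with generic Newton polygon, the polygon of $H$ must lie on or below the generic Newton polygon and have the same endpoints. A gap in $H$ makes one step of the filtration horizontal, so there can be no gap if the connection is geometrically irreducible. What remains is the case where the polygons touch. Here Example~\ref{E:elliptic} shows that there can be a global obstruction. We do not know whether every \emph{irreducible} $F$-isocrystal on a curve comes from a local system with multiplicity $1$.
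\end{remark}

\begin{remark} \label{R:RH}
If $\VV$ is a de Rham local system with associated connection $E$, then modifying $\VV \otimes \calO$ along the lattice $M_x$ gives a Frobenius structure on $E$. Corollary~\ref{C:multiple} supplies the converse, with no hypothesis on the reduction of $X$. Thus, allowing finite extensions of $K$, some multiple of a connection underlies a de Rham $\Qp$-local system if and only if some multiple of it has a Frobenius structure.
\end{remark}

\begin{remark}
Take $X = \mathbb{P}^1$ and a constant isocrystal, and let $H$ be as in Theorem~\ref{T:curves}. The theorem then gives a map from the whole projective line into the weakly admissible locus of the corresponding flag variety, along which the crystalline representations are interpolated by a local system. For the simple isocrystal of slope $1/2$ and $H = \{0,1\}$, one recovers pullbacks of the Gross-Hopkins local system. So this phenomenon is not confined to the Lubin-Tate case, or even to minuscule weights.
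\end{remark}

\end{document}
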